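\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\wX}{\widetilde{X}}
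\newcommand{\wD}{\widetilde{D}}

\begin{document}

\title[Toric varieties and polarized correspondences]
{Characterizations of Toric Varieties via Polarized Correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Meng and Zhang characterized toric pairs by means of a polarized endomorphism that ramifies only along a totally invariant divisor. We show that the endomorphism may be multi-valued, and that no assumption on the singularities is needed.

Let $D$ be a reduced divisor on a normal projective variety $X$. Let $p_1,p_2:Z\to X$ be finite surjective morphisms, quasi-\'etale over $X\setminus D$, with $p_1^{-1}(D)=p_2^{-1}(D)$. If $p_2^*H-p_1^*H$ is big for some big divisor $H$, then a quasi-\'etale cover of $X$ is an equivariant compactification of a principal torus bundle over an abelian variety. If moreover the smooth locus of $X$ has trivial algebraic fundamental group, then $(X,D)$ is a toric pair. We also treat orbifold boundaries and non-compact varieties. The main step is to show that the fundamental group of the pair has polynomial growth.
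\end{abstract}

\maketitle

\section{Introduction}

All varieties are irreducible, quasi-projective and defined over $\C$. By the Lefschetz principle, the theorems and corollaries of this section carry over to any algebraically closed field of characteristic zero.

By a {\it pair} $(X,\Delta)$ we mean a normal variety $X$ of dimension $n\ge1$ together with a divisor
$$\Delta=\sum_E\Big(1-\frac1{m_E}\Big)E,\qquad m_E\in\{1,2,\dots\}\cup\{\infty\}.$$
We do not assume that $K_X+\Delta$ is $\Q$-Cartier. A {\it cover} $p:(Z,\Delta_Z)\to(X,\Delta)$ is a finite surjective morphism such that $m_{p(F)}=e_Fm_F$ for every prime divisor $F$ on $Z$, where $e_F$ is the ramification index. Thus $K_Z+\Delta_Z=p^*(K_X+\Delta)$. When $\Delta=D$ is reduced, a cover is a finite surjective morphism which is quasi-\'etale (\'etale in codimension one) over $X\setminus D$, and $\Delta_Z=p^{-1}(D)$.

A {\it correspondence} on $(X,\Delta)$ consists of two covers $p_i:(Z_i,\Delta_i)\to(X,\Delta)$, $i=1,2$, and a birational map $Z_1\dashrightarrow Z_2$ which is an isomorphism of pairs in codimension one. We regard $p_1,p_2$ as rational maps from one variety $Z$. The correspondence is
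\begin{itemize}
\item {\it polarized} if $X$ is projective, $Z_1=Z_2$, and $p_2^*H\equiv q\,p_1^*H$ for an ample divisor $H$ and a number $q>1$;
\item {\it expanding} if there is a big Cartier divisor $H$ on a projective birational model of $X$ such that $p_2^*H-p_1^*H$ is big, on a projective model of $Z$ where both maps are morphisms.
\end{itemize}
Polarized correspondences are expanding. If $f$ is a polarized or int-amplified endomorphism with $f^{-1}(D)=D$ which is quasi-\'etale on $X\setminus D$, then $(p_1,p_2)=(\mathrm{id},f)$ is an expanding correspondence on $(X,D)$. The polarized case of this is the situation of Meng and Zhang \cite{MZ}.

A {\it torus bundle} is a principal $T$-bundle $P\to A$, where $T$ is an algebraic torus and $A$ is an abelian variety; either may be a point. A projective pair $(X,D)$ is {\it abelo-toric} if $X$ contains a torus bundle $P$ as an open subset, the $T$-action extends to $X$, and $D$ is the sum of the prime divisors in $X\setminus P$. When $A$ is a point, this is a {\it toric pair}.

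Our main result is the following.

\begin{theorem}\label{thm-main}
Let $(X,\Delta)$ be a projective pair with an expanding correspondence. Then there is a Galois cover $\pi:(\wX,\wD)\to(X,\Delta)$ such that
\begin{itemize}
\item[(1)] the pair $(\wX,\wD)$ is abelo-toric, and
\item[(2)] $\pi$ is unramified at the generic points of $\wD$; in particular, $\pi$ is quasi-\'etale if $\Delta$ is reduced.
\end{itemize}
Moreover, $K_X+\Delta\sim_\Q0$ and $(X,\Delta)$ is log canonical.
\end{theorem}

We deduce it from a statement that needs no compactification. An open subset is {\it large} if its complement has codimension at least two.

\begin{theorem}\label{thm-open}
Let $(X,\Delta)$ be a pair with an expanding correspondence. Then there is a Galois cover $(\wX,\wD)\to(X,\Delta)$, with $\wD$ reduced, such that $\wX_{\reg}\setminus\wD$ is a large open subset of a torus bundle $P$.

If $X$ is smooth, $\Delta=0$ and $Z_1=Z_2$, then $\wX=P$. So $X$ is then a finite \'etale quotient of a torus bundle.
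\end{theorem}

Theorem \ref{thm-main} strengthens both characterizations of toric varieties given in \cite{MZ}.

\begin{corollary}\label{cor-toric}
Let $X$ be a normal projective variety with $\pi_1^{\alg}(X_{\reg})$ finite, and let $D$ be a reduced divisor. The following are equivalent.
\begin{itemize}
\item[(1)] There is a quasi-\'etale $\pi:\wX\to X$ such that $(\wX,\pi^{-1}(D))$ is a toric pair.
\item[(2)] The pair $(X,D)$ has a polarized correspondence.
\item[(3)] The pair $(X,D)$ has an expanding correspondence.
\end{itemize}
If $\pi_1^{\alg}(X_{\reg})$ is trivial, they hold if and only if $(X,D)$ is a toric pair.
\end{corollary}

\begin{corollary}\label{cor-hom}
Let a linear algebraic group $G$ act on a normal projective variety $X$ with a dense orbit $O$, and let $D$ be the sum of the prime divisors in $X\setminus O$. Suppose that $(X,D)$ has an expanding correspondence; this holds if $X$ has a $G$-equivariant int-amplified endomorphism. Then $(X,D)$ is a toric pair.
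\end{corollary}

\begin{remark}
Hwang and Nakayama \cite{HN} treated endomorphisms with totally invariant ramification on Fano manifolds of Picard number one. In \cite[Theorem 1.2]{MZ}, $X$ is of klt type and smooth in codimension two, $h^1(X,\mathcal O_X)=0$, and $\pi_1^{\alg}(X_{\reg})$ is trivial. The conclusion there is that $(X,D)$ has non-positive complexity, which gives a toric pair by \cite{BMSZ} when $K_X+D$ is $\Q$-Cartier. Corollary \ref{cor-toric} keeps only the hypothesis on $\pi_1^{\alg}$. Corollary \ref{cor-hom} removes the $\Q$-Cartier hypothesis from \cite[Theorem 1.1]{MZ}.

Meng and Zhong \cite{MZo} extended the smooth rationally connected case to int-amplified endomorphisms. Moraga, Y\'a\~nez and Yeong studied endomorphisms of log Calabi--Yau pairs. They obtained a finite quotient of a toric pair when $X$ is of Fano type and the boundary is reduced \cite{MYY1}. When $X$ is of klt type, they obtained, after a birational modification, a finite quotient of a toric fibration over an abelian variety \cite{MYY2}. Jiang and Luo \cite{JL} treated Galois endomorphisms of smooth varieties.

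These structure theorems concern single-valued maps of varieties of klt type. A correspondence does not in any evident way produce an endomorphism, and our proof uses none of them. For polarized correspondences in arithmetic dynamics, see \cite{JSX}.
\end{remark}

The next examples show that neither the conclusion nor the hypotheses can be simplified.

\begin{example}\label{ex-cone}
Let $L$ be a symmetric ample line bundle on an abelian variety $A\neq0$. Let $X$ be the projective cone over $(A,L)$ and $D$ the divisor at infinity. Multiplication by $2$ on $A$ induces a polarized endomorphism of $X$ which is a cover of $(X,D)$. The vertex is not of klt type, the map $X\dashrightarrow A$ is not a morphism, and $\pi_1(P)$ is a Heisenberg group. So torus bundles cannot be replaced by semi-abelian varieties in Theorem \ref{thm-main}.
\end{example}

\begin{example}\label{ex-sharp}
(1) For correspondences the condition on the ramification is essential. Let $X$ be any normal projective variety, $\phi:X\to\PP^n$ a finite morphism, and $g$ the $q$-th power map of $\PP^n$. A component of $\{\phi(x_2)=g\phi(x_1)\}\subset X\times X$ has finite projections with $p_2^*H\sim q\,p_1^*H$, where $H=\phi^*\mathcal O(1)$.

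(2) Exchanging $p_1$ and $p_2$, our results apply whenever $p_2^*H\equiv q\,p_1^*H$ with $H$ ample and $q\neq1$. They fail for $q=1$, even if the orbits are dense: take a Hecke correspondence on the modular curve $(\PP^1,\{0,1,\infty\})$.

(3) It is not enough that $p_2^*H-p_1^*H$ be nef and non-zero: take the product of a toric pair with an arbitrary pair.
\end{example}

\begin{remark}
The model for Theorem \ref{thm-open} is the theorem of Franks, Shub and Gromov on expanding maps of compact manifolds; see \cite{Gr}. Here the space is not compact and no metric is expanded. Instead we show that most inverse branches of the iterates are short in a logarithmic metric, using estimates in the style of Dinh--Sibony \cite{DS} and Guedj \cite{Gu}. This produces F\o lner sets of polynomial size in the fundamental group. The counting argument of Coulhon and Saloff-Coste \cite{CS} and Gromov's theorem then show that the group is virtually nilpotent.

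We build $P$ by successive torus bundles over the quasi-Albanese variety. Related uses of the Albanese map for nilpotent fundamental groups appear in \cite{AC,CDY,CDHP}.

We do not classify correspondences that are not expanding. Nor do we address the conjecture that a rationally connected manifold with a polarized endomorphism of arbitrary ramification is toric; its analogue for correspondences is false by Example \ref{ex-sharp}(1).
\end{remark}

\section{Preliminary results}

\begin{setup}\label{setup-cover}{\bf Covers and fundamental groups.}
For a pair $(X,\Delta)$ put $X^\circ=X_{\reg}\setminus\Supp\Delta$. Let $\pi_1(X,\Delta)$ be the quotient of $\pi_1(X^\circ)$ by the relations $\gamma_E^{m_E}=1$, where $\gamma_E$ is a small loop around $E$ and $m_E<\infty$. This finitely generated group does not change under isomorphisms in codimension one.

By purity, covers are \'etale over $X^\circ$. By Riemann's existence theorem, they correspond to the finite-index subgroups of $\pi_1(X,\Delta)$. For a cover $p$, the map $p_*:\pi_1(Z,\Delta_Z)\to\pi_1(X,\Delta)$ is an isomorphism onto the corresponding subgroup.

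In particular, each component of the normalized fibre product of two covers is a cover of both, and covers can be transported along isomorphisms in codimension one. This gives two constructions for a correspondence $c=(Z,p_1,p_2)$.
\begin{itemize}
\item[(a)] The $m$-th {\it iterate} $c^m$ is the union of the dominant components of
$$\{(z_1,\dots,z_m)\mid p_2(z_j)=p_1(z_{j+1})\text{ for all }j<m\},$$
with the maps $p_1(z_1)$ and $p_2(z_m)$, again written $p_1$ and $p_2$. Each component defines a correspondence. The total degree of $p_2$ on $c^m$ is $b^m$, where $b$ is the degree of $p_2$ on $Z$.
\item[(b)] If $X'\to X$ is a cover, a dominant component of $X'\times_XZ\times_XX'$ defines a correspondence on $X'$. It is expanding if $c$ is.
\end{itemize}
\end{setup}

\begin{setup}{\bf Notation and terminology.}
A {\it rational correspondence} on a variety $V$ of dimension $k\ge1$ is a triple $c=(Z,p_1,p_2)$ with $p_i:Z\dashrightarrow V$ dominant and generically finite. Fix a nef and big divisor $H$ on a projective model of $V$, and put
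$$\delta(c)=\frac{p_1^*H\cdot(p_2^*H)^{k-1}}{\deg p_2}.$$
Such numbers are always computed on smooth projective models where all the maps involved are morphisms.

We write $D\preceq D'$ if $D'-D$ is pseudo-effective. An intersection number of nef divisors does not decrease when one factor is replaced by a nef divisor that is larger for $\preceq$. Hence another choice of the model and of $H$ changes $\delta$ by a factor bounded independently of $c$. The letter $C$ denotes positive constants, which may change from line to line but are independent of the varying correspondence and of $m$.
\end{setup}

\begin{lemma}\label{lem-decay}
Let $c$ be an expanding correspondence. Then there is $\theta\in(0,1)$ such that $\delta(c')\le C\theta^m$ for every $m$ and every component $c'$ of $c^m$.
\end{lemma}

\begin{proof}
There are a big divisor $H_0$ and $\theta<1$ with $p_1^*H_0\preceq\theta p_2^*H_0$. Dominant pullbacks preserve pseudo-effectivity, so $p_1^*H_0\preceq\theta^mp_2^*H_0$ on $c'$. Since $H$ and $H_0$ are big, $p_1^*H\preceq C\theta^mp_2^*H$. Now intersect with $(p_2^*H)^{n-1}$.
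\end{proof}

Conversely, $c$ is expanding as soon as $\delta(c)<H^n/n$, by Siu's inequality \cite[Theorem 2.2.15]{La}. So our theorems also apply to correspondences whose top dynamical degree exceeds the next one.

\begin{lemma}\label{lem-inv}
Let $\mathcal C$ be a set of rational correspondences on $V$ with $\inf_{c\in\mathcal C}\delta(c)=0$.
\begin{itemize}
\item[(1)] Let $h:V\dashrightarrow B$ be dominant, with $\dim B\ge1$. Suppose that for each $c\in\mathcal C$ there are a rational correspondence $c_B=(Z_B,q_1,q_2)$ on $B$ and a dominant map $h_Z:Z\dashrightarrow Z_B$ with $hp_i=q_ih_Z$. Then $\inf\delta(c_B)=0$.
\item[(2)] Suppose that $V$ is normal and that, for each $c\in\mathcal C$, the normalizations of $V$ in $\C(Z)$ via $p_1$ and $p_2$ are isomorphic in codimension one. If $E$ is an effective Weil $\Q$-divisor on $V$ with $p_1^*E=p_2^*E$ for all $c\in\mathcal C$, then $E=0$.
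\item[(3)] Suppose that $V$ is smooth and all the $p_i:Z\to V$ are finite \'etale. If $Y\subsetneq V$ is closed and $p_1^{-1}(Y)=p_2^{-1}(Y)$ for all $c\in\mathcal C$, then $Y=\emptyset$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Let $l=\dim B$, let $H_B$ be ample on a projective model of $B$, and put $L=h^*H_B$. Let $t$ be the degree of $(p_2^*H)^{k-l}$ on a general fibre of $h_Z$. Since $L\preceq CH$,
$$t\,\delta(c_B)\deg q_2=p_1^*L\cdot(p_2^*L)^{l-1}\cdot(p_2^*H)^{k-l}\le C\,\delta(c)\deg p_2 .$$
Also $t\,(H_B^l)\deg q_2=(L^l\cdot H^{k-l})\deg p_2>0$. Dividing gives $\delta(c_B)\le C\delta(c)$.

(2) Take a smooth projective model containing a large open subset of $V$, with $H$ ample, and let $\overline E$ be the closure of $E$. A component of $p_2^*\overline E$ which is not contracted by $p_2$ is a divisor on both normalizations. So it has the same coefficient in the effective divisor $p_1^*\overline E$. Therefore
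$$(\overline E\cdot H^{k-1})\deg p_2\le p_1^*\overline E\cdot(p_2^*H)^{k-1}\le C\,\delta(c)\deg p_2,$$
and $E=0$.

(3) Blowing up and normalizing commute with \'etale base change. So (2) applies to the normalized blowup of the reduced subscheme $Y$, with $E$ the inverse image divisor of $Y$.
\end{proof}

\section{The fundamental group}

This section is devoted to the following result.

\begin{theorem}\label{thm-nil}
If $(X,\Delta)$ has an expanding correspondence, then $\pi_1(X,\Delta)$ has a nilpotent subgroup of finite index.
\end{theorem}

We identify $(\C^*)^N$ with $(\C/2\pi i\Z)^N$ by the logarithm, and give it the flat metric.

\begin{lemma}\label{lem-coord}
There are non-constant rational functions $u_1,\dots,u_N$ on $X$ and $\eta>0$ with the following properties. Let $W\subset(\C^*)^N$ be the closure of the image of $(u_1,\dots,u_N)$.
\begin{itemize}
\item[(1)] The map $X\dashrightarrow W$ is birational, and its inverse is a morphism $\iota:W\to X^\circ$.
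\item[(2)] Every subset of $W$ of diameter less than $\eta$ is mapped by $\iota$ into a simply connected open subset of $X^\circ$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\overline X$ be a smooth projective compactification of $X^\circ$ with simple normal crossing boundary. Cover it by finitely many coordinate polydiscs in which the boundary is $\{z_1\cdots z_k=0\}$, where the $z_j$ are rational functions regular on the polydisc. Take for the $u_j$ all these functions $z_1,\dots,z_k$, together with the ratios $s_j/s_0$, $j\geq 1$, for a basis $s_0,s_1,\dots$ of a very ample linear system.

The ratios define a morphism $\iota:W\to\overline X$, which is Lipschitz for the Fubini--Study metric. If $\iota(w)$ lies in one of the polydiscs, then $z_j(\iota(w))$ is a coordinate of $w$ for $j\le k$, hence non-zero. This proves (1).

A subset of $W$ of small diameter is mapped into a single polydisc, and each of $z_1,\dots,z_k$ maps it into an open half-plane bounded by a line through $0$. So its image lies in a product of half-discs and discs contained in $X^\circ$.
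\end{proof}

Fix an expanding correspondence $c$, put $b=\deg p_2$, and take $\theta$ from Lemma \ref{lem-decay}. Let $V$ be a smooth projective model of $X$ on which all the $u_j$ are morphisms to $\PP^1$. Let $\omega$ be a K\"ahler form in the class of an ample divisor $H$ on $V$, and let $V^\circ$ be a dense Zariski-open subset common to $V$ and $X^\circ$.

Consider concentric coordinate balls $B_1\subset\dots\subset B_4$ of radii $1,\dots,4$, relatively compact in a chart of $V^\circ$. The covers $p_2$ belonging to the components of $c^m$ are \'etale over $B_4$. Together they have $b^m$ sections $\sigma$ over $B_4$, which we call {\it sheets}.

\begin{lemma}\label{lem-short}
Let $u$ be one of the $u_j$, and put $\varepsilon=\theta^{m/6}$. For all but $C\varepsilon b^m$ sheets $\sigma$, the meromorphic function $v_\sigma=u\circ p_1\circ\sigma$ is holomorphic and nowhere zero on $B_1$, and $|d\log v_\sigma|\le C\varepsilon$ there.
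\end{lemma}

\begin{proof}
{\it Step 1.} Put $\chi(t)=\sqrt{1+t^2}$, and normalize $dd^c$ so that $dd^c\log|w|$ is the Dirac mass at $0\in\C$. On $\PP^1$ we have
$$dd^c\chi(\log|w|)=\nu-[0]-[\infty],\qquad \nu=\chi''(\log|w|)\,d\log|w|\wedge d^c\log|w| ,$$
where $\nu$ is a positive measure of mass $2$.

Let $\varphi=\chi(\log|u|)\geq 0$. Let $\Lambda=b^{-1}p_{2*}p_1^*$ be the averaging operator of $c$, and put $\varphi_m=\Lambda^m\varphi$. Computing with the maps of $c^m$, we find
$$dd^c\varphi_m=T_m^+-T_m^-,$$
where
$$T_m^+=b^{-m}p_{2*}(up_1)^*\nu,\qquad T_m^-=b^{-m}p_{2*}(up_1)^*([0]+[\infty]).$$
These are cohomologous positive closed currents on $V$. Since $u^*\mathcal O(1)\preceq CH$, Lemma \ref{lem-decay} gives
\begin{equation}\label{eq-mass}
\int_VT_m^\pm\wedge\omega^{n-1}\le C\theta^m .
\end{equation}

{\it Step 2.} We claim that
\begin{equation}\label{eq-height}
\int_V\varphi_m\,\omega^n\le C .
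\end{equation}
By \eqref{eq-mass}, the classes of $\theta^{-m}T_m^\pm$ lie in a bounded set. So $T_m^\pm=\theta^m(\alpha_m+dd^c\psi_m^\pm)$, where $\alpha_m\le C\omega$ is smooth and the $\psi_m^\pm$ are $C\omega$-plurisubharmonic with supremum $0$. Put $\psi_m=\psi_m^+-\psi_m^-$. Then $\varphi_m-\theta^m\psi_m$ is constant almost everywhere. As $\Lambda$ fixes constants,
$$\varphi_{m+1}-\varphi_m=\theta^m(\Lambda\psi_m-\psi_m).$$
On a compact K\"ahler manifold, the $C\omega$-plurisubharmonic functions with supremum $0$ are bounded in $L^1$. Apply this to $\psi_m^\pm$ on $V$, and to $\psi_m^\pm\circ p_1$ on a fixed smooth projective model of $Z$. It shows that $\psi_m$ and $\Lambda\psi_m$ are bounded in $L^1(V)$. Summing over $m$ proves \eqref{eq-height}.

{\it Step 3.} We discard sheets three times.

On $B_4$, the current $b^mT_m^-$ is the sum of the divisors of zeros and of poles of all the $v_\sigma$. By Lelong's inequality, a hypersurface of $B_4$ which meets $B_3$ has volume bounded below. So by \eqref{eq-mass}, these divisors meet $B_3$ for at most $C\theta^mb^m$ sheets. Discard them. For the others, $\ell_\sigma=\log v_\sigma$ is holomorphic on $B_3$.

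By \eqref{eq-height}, $\sum_\sigma\int_{B_3}|\operatorname{Re}\ell_\sigma|\le Cb^m$. Discard the at most $C\varepsilon b^m$ sheets whose integral exceeds $1/\varepsilon$. For the others, the mean value property gives $|\operatorname{Re}\ell_\sigma|\le C/\varepsilon$ on $B_2$.

Since $\chi''(t)=(1+t^2)^{-3/2}$, the bound \eqref{eq-mass} for $T_m^+$ now yields, for the remaining sheets,
$$\sum_\sigma\int_{B_2}|d\ell_\sigma|^2\le C\varepsilon^{-3}\theta^mb^m=C\varepsilon^3b^m .$$
Discard the at most $C\varepsilon b^m$ sheets whose integral exceeds $\varepsilon^2$. For the rest, $|d\ell_\sigma|\le C\varepsilon$ on $B_1$, because $d\ell_\sigma$ is holomorphic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-nil}]
Put $\Gamma=\pi_1(X,\Delta)$. Represent generators $s_1,\dots,s_r$ of $\Gamma$ by loops in $V^\circ$ based at a point $x_0$. Cut each loop into finitely many arcs, each contained in a ball $B_1$ as above.

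Fix $m$ and put $\varepsilon=\theta^{m/6}$. Consider the graph whose vertices are the $b^m$ points of $p_2^{-1}(x_0)$ in $c^m$, and whose edges are the $rb^m$ lifts of the loops. By Lemma \ref{lem-short}, all but $C\varepsilon b^m$ edges have the following property: the functions $p_1^*u_j$ are units along the edge, and they map it to a path in $W$ of diameter at most $C\varepsilon$.

Partition $(\C/2\pi i\Z)^N$ by a grid of half-open cubes of a fixed diameter less than $\eta$. If the grid is translated at random, a set of diameter at most $C\varepsilon$ fails to lie in a single cube with probability at most $C\varepsilon$. So for some translate, all but $C\varepsilon b^m$ edges are mapped into a single cube each. Delete the other edges. The remaining graph has a connected component $K$, with $|K|$ vertices, such that at most $C\varepsilon|K|$ deleted edges start in $K$.

The whole of $K$ is mapped into one cube. By Lemma \ref{lem-coord}, $p_1$ maps every cycle in $K$ to a null-homotopic loop in $X^\circ$. Let $(Z',\Delta')$ be the component of $c^m$ containing $K$. Since $p_{1*}:\pi_1(Z',\Delta')\to\Gamma$ is injective, the cycle is trivial in $\pi_1(Z',\Delta')$. Hence its image under $p_2$ is trivial in $\Gamma$.

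Fix a vertex $y_0$ of $K$. For a vertex $y$, choose a path from $y_0$ to $y$ in $K$ and take the class in $\Gamma$ of its image under $p_2$. We have just seen that this class depends only on $y$. It also determines $y$, because $\Gamma$ acts on $p_2^{-1}(x_0)$ by monodromy. These classes therefore form a set $F\subset\Gamma$ with
$$|F|=|K|\le b^m,\qquad |Fs_j^{-1}\setminus F|=|Fs_j\setminus F|\le C\varepsilon|F|\quad\text{for all }j.$$

If $g\in\Gamma$ has word length at most $R=1/(2C\varepsilon)$, then $|Fg\setminus F|\le|F|/2$. On the other hand $\sum_{g\in\Gamma}|Fg\cap F|=|F|^2$. So the ball of radius $R=\theta^{-m/6}/(2C)$ in $\Gamma$ has at most $2|F|\le2b^m$ elements. This holds for all $m$, so $\Gamma$ has polynomial growth. By Gromov's theorem \cite{Gr}, a finitely generated group of polynomial growth has a nilpotent subgroup of finite index.
\end{proof}

\section{Proof of Theorem \ref{thm-open}}

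\begin{setup}\label{setup-U}{\bf The setting.}
Let $U$ be a smooth variety such that $\pi_1(U)$ is torsion-free and nilpotent, and such that $(U,0)$ has an expanding correspondence.

Call a morphism $V'\to V$ of smooth varieties {\it admissible} if it identifies $V'$ with a large open subset of a finite \'etale cover of $V$. Let $\cU$ be the class of varieties having an admissible morphism to $U$.

Let $V\in\cU$. Then $\pi_1(V)$ is torsion-free and nilpotent. Every correspondence on $(V,0)$ is given by two admissible morphisms $p_1,p_2:Z\to V$ with $Z\in\cU$. By \ref{setup-cover} and Lemma \ref{lem-decay}, the infimum of $\delta$ over these correspondences is $0$. So Lemma \ref{lem-inv} applies to them.
\end{setup}

\begin{lemma}\label{lem-indep}
Suppose that for every $V\in\cU$ we are given a coherent sheaf $\mathcal E_V$ and a finite-dimensional $\C$-subspace $W_V$ of its generic stalk. Suppose that every admissible $p:V'\to V$ induces an isomorphism $p^*\mathcal E_V\cong\mathcal E_{V'}$ which maps $W_V$ onto $W_{V'}$. Then a basis of $W_V$ is linearly independent over $\C(V)$.
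\end{lemma}

\begin{proof}
The kernel of the evaluation of $W_V$ at a general point defines a rational map $\gamma$ from $V$ to a Grassmannian of $W_V$. Let $B$ be the closure of its image. For each correspondence, $\gamma p_2=g\gamma p_1$ with $g=(p_2^*)^{-1}p_1^*\in\mathrm{GL}(W_V)$.

The automorphism $g$ of $B$ preserves the Pl\"ucker polarization. If $\dim B\ge1$, then $\delta(B,\mathrm{id},g)=\deg B$ for every correspondence, which contradicts Lemma \ref{lem-inv}(1). So $\gamma$ is constant. Its value consists of elements of $W_V$ that vanish at a general point, and is therefore zero.
\end{proof}

\begin{definition}
A {\it system of quotients} assigns to each $V\in\cU$ a dominant morphism $h_V:V\to P_V$ to a torus bundle, such that
\begin{itemize}
\item[(a)] $h_V$ is surjective on $\pi_1$ and bijective on $H^1(-,\Q)$; and
\item[(b)] for each admissible $p:V'\to V$ there is a finite \'etale $q:P_{V'}\to P_V$ with $h_Vp=qh_{V'}$.
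\end{itemize}
Its {\it dimension} is the common dimension of the $P_V$.
\end{definition}

\begin{lemma}\label{lem-alb}
The quasi-Albanese morphisms form a system of quotients.
\end{lemma}

\begin{proof}
The quasi-Albanese variety $P_V$ is semi-abelian, hence a torus bundle. Its fundamental group is $H_1(V,\Z)$ modulo torsion, and its invariant $1$-forms pull back isomorphically to the space $W_V$ of logarithmic $1$-forms on $V$; see \cite{Ii}. This gives (a).

A finite-index subgroup of a finitely generated nilpotent group has the same $H_1(-,\Q)$ as the group. So an admissible morphism induces an isogeny, up to translation, of the quasi-Albanese varieties. This gives (b). Lemma \ref{lem-indep}, applied to $\Omega^1_V$ and $W_V$, shows that $h_V$ is dominant.
\end{proof}

\begin{lemma}\label{lem-fibre}
Let $h:V\to P$ belong to a system of quotients. Then $h$ is smooth on a large open subset $V^s$, the image $h(V^s)$ is large in $P$, and a general fibre $F$ is irreducible. Moreover,
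$$\pi_1(F)\to\pi_1(V)\to\pi_1(P)\to1$$
is exact.
\end{lemma}

\begin{proof}
Let $V^s$ be the smooth locus of $h$. By (b), $p^{-1}(V^s)=(V')^s$ for every admissible $p:V'\to V$. So $V^s$ is large by Lemma \ref{lem-inv}(2).

Let $V\to S\to P$ be the factorization through the normalization $S$ of $P$ in the algebraic closure of $\C(P)$ in $\C(V)$. The morphism $h$ has \'etale-local sections through each point of $V^s$, and $S$ is normal. Hence $S\to P$ is \'etale on the image $S^s$ of $V^s$, and $V^s\to S$ is smooth. Say that a prime divisor of $S$ is {\it missed} if it does not meet $S^s$. Let $E_V\subset P$ be the image of the union of the missed divisors.

We claim that $q^{-1}(E_V)=E_{V'}$ for $p$ and $q$ as in (b). Write $S'\to P'$ for the objects attached to $V'$, and let $\widehat V\supset V'$ be the finite \'etale cover of $V$. The scheme $V^s\times_SS'$ is smooth over $S'$ with irreducible generic fibre, so it is irreducible. The preimage of $V^s$ in $\widehat V$ is finite over it and of the same dimension, hence maps onto it. Since $V'$ is large in $\widehat V$, a prime divisor of $S'$ is missed exactly when its image in $S$ is missed.

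Next, $V\times_PP'$ is connected by (a), so $S\times_PP'$ is irreducible. Thus the finite morphism $S'\to S\times_PP'$ is surjective. The claim follows.

By Lemma \ref{lem-inv}(1) and (3), $E_V$ is empty. So $S^s$ is large, and $S\to P$ is \'etale by purity. By (a), $S=P$. This proves the first assertion.

For the last one we use \cite[Lemma 1.5]{No}: the sequence is exact for a dominant morphism of smooth varieties with connected general fibre, provided that each fibre over a large open subset of the base contains a point where the morphism is smooth.
\end{proof}

\begin{proposition}\label{prop-max}
For a system of quotients of maximal dimension, $\pi_1(U)\to\pi_1(P_U)$ is an isomorphism.
\end{proposition}

\begin{proof}
Suppose not. For $V\in\cU$ write $h:V\to P$ for the quotient, $A$ for the abelian base of $P$, and $F$ for a general fibre of $h$. Put $\Gamma=\pi_1(V)$ and $N=\ker(\Gamma\to\pi_1(P))$. By Lemma \ref{lem-fibre}, $N$ is the image of $\pi_1(F)$. By the same lemma, $h^*$ maps distinct prime divisors to non-zero reduced divisors without common components. Define
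$$M_V=\{u\in\C(V)^*\mid\dv_V(u)=h^*E_u\text{ for a divisor }E_u\text{ on }P\}\big/\,\C(P)^* .$$

{\it Step 1. The group $M_V$ embeds in $\Hom(N,\Z)^\Gamma$ with finite index.}
A function $u$ as above lifts $h$ to the $\C^*$-bundle over $P$ defined by $E_u$. Since $P$ is aspherical, the fundamental group of this bundle is a central extension of $\pi_1(P)$ by $\Z$. We obtain a conjugation-invariant homomorphism $N\to\Z$. On $\pi_1(F)$ it is the winding number of $u|_F$. If it vanishes, then $u$ is constant on general fibres, so $u\in\C(P)$. This gives the embedding.

By (a) and the five-term exact sequence, $\Hom(N,\Q)^\Gamma$ embeds in
$$I=\ker\big(h^*:H^2(P,\Q)\to H^2(V,\Q)\big).$$
It remains to show that $u\mapsto c_1(E_u)$ maps $M_V\otimes\Q$ onto $I$.

Let $\beta\in I$. Over a dense open subset of $P$, the morphism $h$ has a finite \'etale multisection, so $\beta$ vanishes there. Hence a multiple of $\beta$ equals $c_1(E)$ for a divisor $E$. Let $\overline V$ be a smooth projective compactification of $V$. Since $h^*E$ is rationally homologous to zero on $V$, a multiple $h^*(kE)$ is the restriction of an algebraically trivial divisor on $\overline V$. By the weight-one part of (a), $\Pic^0(A)\to\Pic^0(\overline V)$ is surjective. So $h^*(kE-E_0)$ is principal on $V$ for some $E_0$ coming from $\Pic^0(A)$. This completes Step 1.

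{\it Step 2. Construction of a new system.}
Let $\mathfrak n\subset\mathfrak g$ be the rational Malcev Lie algebras of $N\subset\Gamma$. Then $\Hom(N,\Q)^\Gamma$ is dual to $\mathfrak n/[\mathfrak g,\mathfrak n]$. By (b), admissible morphisms induce isomorphisms on $\mathfrak g$ and $\mathfrak n$. By assumption $\mathfrak n\ne0$, and $\mathfrak g$ is nilpotent. So the lattices $M_V$ all have the same positive rank. In particular, for admissible $p$ the injection $p^*:M_V\to M_{V'}$ has finite cokernel.

For $\mu\in M_V$, the functions in the class $\mu$ which are regular on $h^{-1}(O)$, for $O\subset P$ open, form together with $0$ an invertible sheaf $\mathcal L_\mu$ on $P$. Put
$$P^+_V=\operatorname{Spec}_P\bigoplus_{\mu\in M_V}\mathcal L_\mu .$$
This is a principal bundle over $P$ under the torus $\Hom(M_V,\C^*)$, and $h$ lifts tautologically to $h^+:V\to P_V^+$. Since $\Pic(A)\to\Pic(P)$ is surjective, $P_V^+$ is the fibre product of $P$ with another torus bundle over $A$. So it is itself a torus bundle. Condition (b) holds for $h^+$, because $p^*M_V$ has finite index in $M_{V'}$.

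{\it Step 3. The morphism $h^+$ is dominant and satisfies {\rm(a)}.}
Let $u_1,\dots,u_r$ represent a basis of $M_V$. The forms $d\log u_j$ have independent classes in $H^1(F,\C)$. Apply Lemma \ref{lem-indep} to their span in the generic stalk of $\Omega^1_{V/P}$. It shows that the $u_j$ are algebraically independent over $\C(P)$. So $h^+$ is dominant.

Suppose that $h^+$ is not surjective on $\pi_1$. Then there are a prime number $k$ and $u\in M_V\setminus kM_V$ whose winding numbers on $F$ are all divisible by $k$. So $u$ is a $k$-th power on general fibres, hence on the geometric generic fibre. By Kummer theory, $u=aw^k$ with $a\in\C(P)^*$ and $w\in\C(V)^*$. Then $k\dv_V(w)$ is a pullback from $P$. By the property of $h^*$ noted at the start, so is $\dv_V(w)$. This contradicts $u\notin kM_V$.

Hence $h^+$ is surjective on $\pi_1$, and so injective on $H^1$. It is surjective on $H^1$ because $h$ is. We have found a system of larger dimension, a contradiction.
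\end{proof}

\begin{proposition}\label{prop-open}
There is a system of quotients in which every $h_V$ identifies $V$ with a large open subset of $P_V$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem-alb}, there is a system of maximal dimension $l$. Suppose that $l<n=\dim U$. Choose projective models on which $h_U$ is a morphism. Let $H$ be ample on the source, and let $L$ be the pullback of an ample divisor on the target.

Take any correspondence on $(U,0)$ and a general fibre $F$ of $h_U$. By Proposition \ref{prop-max}, $\pi_1(F)\to\pi_1(U)$ is trivial. So $p_2^{-1}(F)$ has $\deg p_2$ components. On the closure of each of them, $p_1^*H$ and $p_2^*H$ are nef and big. Therefore
$$\deg p_2\le p_1^*H\cdot(p_2^*H)^{n-l-1}\cdot(p_2^*L)^l\le C\,\delta(c)\deg p_2 .$$
This contradicts $\inf\delta=0$.

So $l=n$. By Lemma \ref{lem-fibre}, each $h_V$ is birational, is \'etale in codimension one, and has large image. It is \'etale by purity, hence an open immersion.
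\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-open}]
By Theorem \ref{thm-nil}, $\pi_1(X,\Delta)$ has a torsion-free nilpotent normal subgroup of finite index. Let $(\wX,\wD)$ be the corresponding Galois cover. It has an expanding correspondence by \ref{setup-cover}(b).

As $\pi_1(\wX,\wD)$ is torsion-free, the loops $\gamma_E$ with $m_E<\infty$ are trivial in it. So no cover of $(\wX,\wD)$ ramifies over such a divisor $E$. Hence the fractional part of $\wD$ has the same pullback under the two maps of any correspondence. By Lemmas \ref{lem-decay} and \ref{lem-inv}(2), it is zero.

Thus $\wD$ is reduced, and $U=\wX_{\reg}\setminus\wD$ is as in \ref{setup-U}. Proposition \ref{prop-open} gives the first assertion, with $P=P_U$.

In the situation of the second assertion, $U=\wX$. The components of the iterates of the lifted correspondence consist of finite \'etale morphisms $p_i:Z\to U$. They extend to finite \'etale morphisms $q_i:P_Z\to P$. Since $p_i$ is finite, $q_i^{-1}(U)=Z$ for $i=1,2$. So $P\setminus U$ is empty by Lemma \ref{lem-inv}(3).
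\end{proof}

\section{Proof of Theorem \ref{thm-main}}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Take $\pi:(\wX,\wD)\to(X,\Delta)$ and $U=\wX_{\reg}\setminus\wD\subset P$ as in the proof of Theorem \ref{thm-open}. Let $T$ and $A$ be the torus and the base of $P$.

For a smooth projective toric variety $Y$ with torus $T$, put $\overline P=P\times^TY$. This is a smooth projective variety, and $\partial=\overline P\setminus P$ has simple normal crossings. Invariant volume forms on $A$ and $T$ define a rational $n$-form $\Omega$ with divisor $-\partial$. Up to a scalar, it is the only logarithmic $n$-form on $P$.

{\it Step 1. The components of $\wD$.}
For a component $E$ of $\wD$ put $a(E)=1+\ord_E\Omega$. This is the log discrepancy of $E$ for $(\overline P,\partial)$, so $a(E)\ge0$.

By Proposition \ref{prop-open}, a correspondence on $(\wX,\wD)$ is birational to a pair of finite \'etale morphisms $P_Z\to P$ of torus bundles. So $p_1^*\Omega$ and $p_2^*\Omega$ are logarithmic on $P_Z$, hence proportional. Let $F$ be a prime divisor of the correspondence lying over $\wD$, and let $e_i$ be its ramification index for $p_i$. Comparing orders along $F$ gives
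$$e_1\,a(p_1(F))=e_2\,a(p_2(F)).$$
Thus $\sum_Ea(E)E$ has the same pullback under $p_1$ and $p_2$. By Lemma \ref{lem-inv}(2), all the $a(E)$ vanish.

It follows that $\dv(\Omega)=-\wD$ on $\wX$. So $K_{\wX}+\wD\sim0$, and $(\wX,\wD)$ has the same log discrepancies as $(\overline P,\partial)$. Hence $K_X+\Delta\sim_\Q0$, and $(X,\Delta)$ is log canonical because this property descends along covers \cite[Proposition 5.20]{KM}.

A divisor of log discrepancy $0$ over a simple normal crossing pair is extracted by successively blowing up strata. So after changing $Y$, every component of $\wD$ is a component of $\partial$. Then every prime divisor of $\wX$ is a divisor on $\overline P$.

{\it Step 2. The pair $(\wX,\wD)$ is abelo-toric.}
Let $H$ be ample on $\wX$. Pull it back to a common resolution of $\wX$ and $\overline P$, and let $H'$ be its pushforward to $\overline P$. By Step 1,
$$H^0(\overline P,kH')=H^0(\wX,kH)\quad\text{for all }k\ge0.$$
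The group $\Pic(\overline P)$ is generated by $\Pic(A)$ and the components of $\partial$. So every divisor on $\overline P$ is linearly equivalent to a $T$-invariant one. Hence $T$ acts on the section ring of $H'$, and on its Proj, which is $\wX$.

Since $H'$ is big, a multiple of it is linearly equivalent to the sum of an ample and an effective divisor. Choosing a $T$-eigensection, we may take the effective divisor to be $T$-invariant. It is then the sum of a divisor supported in $\partial$ and the pullback of an effective divisor on $A$. The latter is nef, and can be absorbed into the ample part.

So $|kH'|$ embeds $P$ for large and divisible $k$. That is, $P$ is a $T$-stable open subset of $\wX$. It misses $\wD$ by Step 1, so $P=\wX_{\reg}\setminus\wD$. This proves (1).

{\it Step 3. Removing the ramification along $\wD$.}
The Galois group $G$ of $\pi$ preserves $P=\wX_{\reg}\setminus\wD$. It acts on $A$, which is the Albanese variety of $\overline P$. Let $M$ be the character lattice of $T$. The generic fibre of $P\to A$ has coordinate ring $\bigoplus_{\mu\in M}\C(A)x^\mu$, whose units are the non-zero homogeneous elements. So each $g\in G$ satisfies $g^*x^\mu\in\C(A)^*x^{\lambda\mu}$ for some $\lambda\in\mathrm{GL}(M)$ of finite order. In particular, $G$ normalizes $T$.

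Suppose that $g$ fixes a component $E$ of $\wD$ pointwise. By Step 1, $E$ dominates $A$, so $g$ acts trivially on $A$. Also $\ord_Ex^\mu=\langle\mu,v\rangle$ for a non-zero cocharacter $v$, and the $x^\mu|_E$ with $\mu\in v^\perp$ are linearly independent over $\C(A)$. Hence $\lambda-1$ maps $M$ into $v^\perp$ and kills $v^\perp$. Being unipotent and of finite order, $\lambda=1$. So $g$ is the translation by a morphism $A\to T$, which is constant. Thus $g\in T$.

Now replace $\wX$ by its quotient by the normal subgroup $G\cap T$. This subgroup acts freely on $P$, so the quotient is again a Galois cover of $(X,\Delta)$ and is abelo-toric. It satisfies (2), because $G\cap T$ contains the inertia groups of all the components of $\wD$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-toric}]
Assume (1). The squaring map of the torus extends to an endomorphism $g$ of $\wX$ which acts on $\Pic(\wX)$ as multiplication by $2$. Then $(\pi,\pi\circ g)$ is a polarized correspondence. So (1) implies (2), and clearly (2) implies (3).

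Assume (3), and take the quasi-\'etale cover $\wX$ given by Theorem \ref{thm-main}. The group $\pi_1^{\alg}(\wX_{\reg})$ is finite. The morphism $P\to A$ extends to $\wX_{\reg}$ and is surjective on fundamental groups. So $A$ is a point, and (1) holds. If $\pi_1^{\alg}(X_{\reg})$ is trivial, every quasi-\'etale cover of $X$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-hom}]
A finite surjective $G$-equivariant endomorphism $f$ satisfies $f^{-1}(O)=O$ and is \'etale on $O$; see the proof of \cite[Theorem 1.1]{MZ}. So $(\mathrm{id},f)$ is a correspondence on $(X,D)$, and it is expanding if $f$ is int-amplified.

Now assume that $(X,D)$ has an expanding correspondence. We may suppose that $G$ is connected and acts faithfully. Take $\pi$ as in Theorem \ref{thm-open}. Then $\pi^{-1}(O)$ is finite \'etale over $O$ and is contained in a torus bundle. Every morphism $\mathbb A^1\to O$ lifts to $\pi^{-1}(O)$, and is therefore constant.

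So $G$ contains no additive subgroup, which means that $G$ is a torus. Being commutative and faithful, it acts freely on $O$. As $O$ is affine, $X\setminus O=D$. Hence $(X,D)$ is a toric pair.
\end{proof}

\end{document}
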